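\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\B}{\mathbf B}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Mixed Schur--Weyl duality and tensor ideals]{Mixed Schur--Weyl duality and tensor ideals in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the thick tensor ideals of tilting modules for $GL_n$ in every characteristic $p>0$. Using this, we determine which idempotents of the walled Brauer algebras can vanish on the mixed tensor powers of an object in a symmetric tensor category. If any nonzero one vanishes, the vanishing ones are those of a unique semisimple object of the higher Verlinde category $\Ver_{p^\infty}$. It follows that the Grothendieck ring of every symmetric tensor category of moderate growth maps canonically to that of $\Ver_{p^\infty}$, and that the growth dimension is a ring homomorphism with values in $\bigcup_r\Z[2\cos(\pi/p^r)]$.
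\end{abstract}
\maketitle

\section{Introduction}

Mixed Schur--Weyl duality describes the endomorphisms of the $GL(V)$-module $V^{\otimes r}\otimes (V^*)^{\otimes t}$ by means of the walled Brauer algebra $\mathscr B_{r,t}(\dim V)$. In \cite{RS}, Rui and Song extended it to higher levels over $\C$. In the range where the action is faithful, they computed decomposition numbers from the tilting summands of the mixed tensor space. Outside that range, the first question is which summands disappear.

This question makes sense for any object $Y$ of a symmetric tensor category, since $\mathscr B_{r,t}(\delta)$ acts on $Y^{r,t}=Y^{\otimes r}\otimes (Y^*)^{\otimes t}$ for $\delta=\dim Y$. Let $\D_\delta$ be Deligne's category, the additive Karoubi envelope of the category of walled Brauer diagrams with parameter $\delta$. The objects killed by the functor $\D_\delta\to\mathcal C$ attached to $Y\in\mathcal C$ form a prime thick tensor ideal $P_Y$. In characteristic zero, every nonzero proper thick tensor ideal comes from a super vector space \cite{Com,C1}. We solve the corresponding problem over an algebraically closed field $\Bbbk$ of characteristic $p>0$. The main step is the same problem for the category $\Tilt(GL_n)$ of tilting modules. From now on, \emph{ideal} in a category means thick tensor ideal.

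A \emph{word} is a sequence $a=(a_1,a_2,\dots)$ with $a_j\in\{1,\dots,p\}$ and $a_j=1$ for large $j$. Its size is $\prod_j a_j$. A \emph{type} of size $n$ is a finite multiset $\varphi$ of words whose sizes add up to $n$. Put $q_j=\exp(\pi\sqrt{-1}/p^j)$. Let $d_\varphi\in GL_n(\C)$ be the diagonal matrix with entries
\[
\prod_{j\ge1} q_j^{s_j},\qquad a\in\varphi,\quad s_j\in\{a_j-1,a_j-3,\dots,1-a_j\}.
\]
For a tilting module $T$, let $f_\varphi(T)$ be the value of its formal character at $d_\varphi$. Two indecomposable tilting modules lie in the same \emph{cell} if they generate the same ideal.

\begin{Theorem}\label{A}
Let $n\ge1$ and let $p$ be any prime.
\begin{enumerate}
\item The map $\varphi\mapsto P_\varphi=\{T\mid f_\varphi(T)=0\}$ is a bijection from the types of size $n$ to the prime ideals of $\Tilt(GL_n)$.
\item The ideals of $\Tilt(GL_n)$ are the intersections of ideals $P_\varphi$. In particular, $T$ is a summand of $T'\otimes S$ for some tilting module $S$ if and only if $f_\varphi(T')=0$ implies $f_\varphi(T)=0$ for all $\varphi$.
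\item The cells are in bijection with the types of size $n$ in which no word is repeated.
\end{enumerate}
\end{Theorem}

Let $\Ver_{p^\infty}=\bigcup_r\Ver_{p^r}$ be the union of the higher Verlinde categories of \cite{BEO,C2}.

\begin{Theorem}\label{Bthm}
For $\delta\in\Bbbk$, the map $X\mapsto P_X$ is a bijection from the isomorphism classes of semisimple objects of dimension $\delta$ in $\Ver_{p^\infty}$ to the nonzero prime ideals of $\D_\delta$. Every ideal of $\D_\delta$ is an intersection of prime ideals.
\end{Theorem}

A symmetric tensor category is understood to be $\Bbbk$-linear, abelian and rigid, with $\End(\mathbf 1)=\Bbbk$ and all objects of finite length $\ell$. It has \emph{moderate growth} if the growth dimension $\gd(Y)=\lim_N\ell(Y^{\otimes N})^{1/N}$ is finite for all $Y$.

\begin{Theorem}\label{Cthm}
Let $\mathcal C$ be a symmetric tensor category of moderate growth over $\Bbbk$. For each $Y\in\mathcal C$ there is a unique semisimple $X(Y)\in\Ver_{p^\infty}$ with the same dimension as $Y$ and with $P_{X(Y)}=P_Y$. This assignment induces a ring homomorphism
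\[
K_0(\mathcal C)\longrightarrow K_0(\Ver_{p^\infty}),
\]
and $\gd(Y)=\FP X(Y)$. Hence $\gd$ is a ring homomorphism from $K_0(\mathcal C)$ to $\bigcup_r\Z[2\cos(\pi/p^r)]$.
\end{Theorem}

We comment on earlier work. Ostrik \cite{Os} classified the ideals of tilting modules for quantum groups. For algebraic groups, Andersen \cite{An} studied cells and worked out examples of small rank, and the maximal ideal for $GL_n$ is described in \cite{BEEO}. Achar, Hardesty and Riche \cite{AHR} conjectured a recursive description of the cells in terms of nilpotent orbits and the cells of their reductive centralizers. Proposition~\ref{cells} proves such a recursion for $GL_n$, with no restriction on $p$. Tilting modules for centralizers also occur in the work of Achar and Hardesty \cite{AH}, where $p$ exceeds the Coxeter number.

Benson, Etingof and Ostrik \cite{BEO} conjectured that every $\mathcal C$ as in Theorem~\ref{Cthm} has a symmetric tensor functor to $\Ver_{p^\infty}$. We do not construct this functor. Theorem~\ref{Cthm} proves what the conjecture predicts for Grothendieck rings and growth dimensions, which was known for Frobenius exact categories \cite{CEO}. The use of representations of symmetric groups as invariants of objects is taken from \cite{CEO,C3}.

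Our method uses the level zero action of a loop algebra on the character ring of $GL_n$, as in \cite{CR}. The description of its extremal weight spaces is modelled on \cite{CP,BN}. The new point is Theorem~\ref{layer}: a specialization of characters sends indecomposable tilting modules for $GL_n$ to indecomposable tilting modules for a centralizer, or to zero. The deepest input to that theorem is Turner's formula for RoCK blocks. We do not need the character formulas in terms of $p$-Kazhdan--Lusztig polynomials \cite{EL}.

Section~2 collects known results. Section~3 introduces the specialization, and Section~4 computes it on tilting modules. Theorems~\ref{A}, \ref{Bthm} and~\ref{Cthm} are proved in Sections~5, 6 and~7.

\section{Tensor ideals and tilting modules}

An \emph{ideal} in a rigid Krull--Schmidt symmetric monoidal category is a class of objects closed under direct sums, summands and tensoring with arbitrary objects. It is \emph{prime} if it is proper and its complement is closed under $\otimes$. The ideal $\langle T\rangle$ generated by $T$ consists of the summands of the objects $T\otimes S$. The following facts are standard.

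\begin{lemma}\label{ideals}
\begin{enumerate}
\item If $T\in\langle T'\rangle$, then $T$ is a summand of $T'\otimes T'^*\otimes T$.
\item An ideal disjoint from a nonempty $\otimes$-closed class $\Sigma$ is contained in a prime ideal disjoint from $\Sigma$.
\item Every ideal is an intersection of prime ideals.
\end{enumerate}
\end{lemma}
\begin{proof}
A split surjection $T'\otimes S\to T$ factors through $T'\otimes T'^*\otimes T$ by adjunction, which gives (1). An ideal that is maximal among those disjoint from $\Sigma$ is prime, which gives (2). An ideal containing a power of $T$ contains $T$, by (1). So (3) follows from (2).
\end{proof}

Let $V$ be the natural module of $GL_n$, and let $K=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]^{\Sy_n}$ be the character ring. Put $\rho=(n-1,\dots,1,0)$. We label a dominant weight $\mu$ also by the set $B$ of entries of $\mu+\rho$, called \emph{beads}. Thus $\chi(\mu)=\chi(B)$ is the Weyl character and $T(\mu)=T(B)$ is the indecomposable tilting module.

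A bead $pg+p-j$ with $1\le j\le p$ lies on \emph{runner} $j$ at \emph{level} $g$. The \emph{content} of $B$ is $c=(c_1,\dots,c_p)$, where $c_j$ is the number of beads on runner $j$. Write $c^+$ for its decreasing rearrangement. We have $K=\bigoplus_cK_c$, where $K_c$ is spanned by the $\chi(B)$ of content $c$. By the linkage principle, rational modules decompose in the same way. We write $\pr_c$ for the projections.

We use the following facts from \cite{Do} and \cite[Chapter II.E]{Jz}. Here $\mu^{\mathsf t}$ is the transposed partition and $[1]$ denotes Frobenius twist.
\begin{enumerate}
\item[(T1)] The characters $\ch T(\mu)$ are unitriangular in the $\chi(\mu)$ for the dominance order. The tilting modules are the summands of direct sums of tensor products of the modules $\Lambda^kV$ and $\det^{-1}$.
\item[(T2)] Let $n=n'+n''$ and $\mu=(\mu',\mu'')$. The part of $\ch T(\mu)$ of lowest degree in the last $n''$ variables is $\ch T(\mu')\ch T(\mu'')$. The same holds for Weyl characters.
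\item[(T3)] For a partition $\mu$ with at most $n$ parts, the multiplicity of $T(\mu)$ in $\bigotimes_j\Lambda^{\alpha_j}V$ is $\dim L(\mu^{\mathsf t})_\alpha$. Here $L(\mu^{\mathsf t})$ is the simple module for a large general linear group. The module $T(\mu)$ is a summand of $V^{\otimes|\mu|}$ exactly when $\mu$ is $p$-regular. In that case $(T(\mu):\chi(\nu))$ is the decomposition number $[S^\nu:D^\mu]$ of the symmetric group.
\item[(T4)] For $St=T((p-1)\rho)$ we have $St\otimes T(\mu)^{[1]}\cong T((p-1)\rho+p\mu)$.
\end{enumerate}

Let $B$ have content $c$, with levels $g_1>\dots>g_{c_j}$ on runner $j$. Its \emph{quotient} consists of the dominant weights $\nu^{(j)}=(g_k-c_j+k)_{1\le k\le c_j}$. The next result is a special case of Turner's formula for RoCK blocks \cite[Theorem~132]{Tu}. For $d<p$ it goes back to \cite{CT,LM}.

\begin{Theorem}[Turner]\label{rock}
Suppose $c_j-c_{j+1}\ge d$ for $1\le j<p$. Let $i<p$ and let $\gamma$ be a partition of $d$. Let $\mu$ have content $c$, quotient $\gamma$ on runner $i$, and zero quotient on the other runners. Then $\mu$ is $p$-regular. If $\nu$ is a partition of $|\mu|$ with content $c$, then
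\[
[S^\nu:D^\mu]=\sum_{\kappa\vdash d}\,(T(\gamma):\chi(\kappa))\;c^{\kappa}_{\nu^{(i)},\,(\nu^{(i+1)})^{\mathsf t}}
\]
when $\nu^{(j)}=0$ for $j\ne i,i+1$, and $[S^\nu:D^\mu]=0$ otherwise. Here $T(\gamma)$ is the tilting module for $GL_d$, and the last factor is a Littlewood--Richardson coefficient.
\end{Theorem}

Finally, we need two facts from \cite{BEO} about the finite symmetric tensor categories $\Ver_p\subset\Ver_{p^2}\subset\cdots$.
\begin{enumerate}
\item[(V1)] There is a symmetric monoidal functor $\Tilt(SL_2)\to\Ver_{p^j}$. The image of $T$ has Frobenius--Perron dimension $(\ch T)(q_j)$.
\item[(V2)] For a word $a$, let $X_a$ be the tensor product over $j$ of the images in $\Ver_{p^j}$ of the simple tilting modules of dimension $a_j$. Then $X_a=0$ if $a_1=p$. The remaining $X_a$ are the simple objects of $\Ver_{p^\infty}$, each occurring once.
\end{enumerate}
For a type $\varphi$, put $X_\varphi=\bigoplus_{a\in\varphi}X_a$. Its dimension is the size of $\varphi$, read in $\Bbbk$.

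\section{Characters and evaluation modules}

In this section and the next, $\lambda=(\lambda_1,\dots,\lambda_p)$ is a partition of $n$ with at most $p$ parts. Put $\lambda_{p+1}=0$, $m_i=\lambda_i-\lambda_{i+1}$ and
\[
H_\lambda=GL_{m_1}\times\dots\times GL_{m_p}.
\]
This is the reductive centralizer of a nilpotent matrix with $m_i$ Jordan blocks of size $i$. We call $i$ a \emph{colour}. Take variables $y_{i,b}$ for $1\le b\le m_i$, and put
\[
w_{i,b}=y_{i,b}^p,\qquad z_{i,b}=(-1)^{i-1}w_{i,b}.
\]
Let $R_\lambda$ be the character ring of $H_\lambda$ in the variables $w_{i,b}$. Write $w_i$ for the list of the $w_{i,b}$, and $z_{\ge j}$ for the list of the $z_{i,b}$ with $i\ge j$. The latter has length $\lambda_j$.

Put $q=q_1$. Let $\tau$ be the ring homomorphism which substitutes for $x_1,\dots,x_n$ the $n$ elements
\[
y_{i,b}\,q^{s},\qquad s\in\{i-1,i-3,\dots,1-i\}.
\]

\begin{lemma}\label{pos}
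If $T$ is tilting, then $\tau(T):=\tau(\ch T)$ has nonnegative real coefficients. Hence $\{T\mid\tau(T)=0\}$ is an ideal.
\end{lemma}
\begin{proof}
Write $V=\bigoplus_iL(i-1)\otimes\Bbbk^{m_i}$ as a module for the product of $SL_2$ and a torus. For $i\le p$, each $\Lambda^kL(i-1)$ is zero, trivial or a summand of a tensor power of $L(i-1)$, so it is tilting. By (T1), every torus weight space of $T$ is therefore a tilting $SL_2$-module. The character of such a module is nonnegative at $q$, by (V1).
\end{proof}

Multiplication by the Vandermonde determinant $a_\rho$ identifies $K$ with $\Lambda^nU$, where $U=\Z[x^{\pm1}]$. Here $\chi(B)$ becomes the wedge of the $x^\beta$, $\beta\in B$, in decreasing order. Put $v=x^p$ and $u_j=x^{p-j}$. Then $u_1,\dots,u_p$ is a basis of $U$ over $\Z[v^{\pm1}]$. A $p\times p$ matrix $g=g(v)$ acts on $K$ by $\Lambda^ng$. We allow its entries to involve further indeterminates. Let $\Delta_i(g)$ be its leading principal minor of size $i$.

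Let $B_0$ be the set of content $\lambda$ with zero quotient, and put $T_0=T(B_0)$. Any other set of nonnegative beads of content $\lambda$ has a larger sum, so $\ch T_0=\chi(B_0)$. For $B$ of content $\lambda$, consider the permutation which rearranges its beads runner by runner, keeping the order on each runner. Let $\epsilon(B)$ be its sign, divided by the corresponding sign for $B_0$. Define a linear map
\begin{equation}\label{evdef}
\ev:K_\lambda\to R_\lambda,\qquad \ev\chi(B)=\epsilon(B)\prod_{j=1}^ps_{\nu^{(j)}}(z_{\ge j}),
\end{equation}
where the $s_\nu$ are Laurent Schur polynomials. Put $C=\tau(T_0)$.

\begin{lemma}\label{eval}
\begin{enumerate}
\item $\tau(K_c)=0$ unless $c^+\unlhd\lambda$.
\item $\tau(\alpha)=C\ev(\alpha)$ for $\alpha\in K_\lambda$.
\item $C$ is a nonzero multiple of a monomial times a product of factors $y_{i,b}-q^sy_{l,b'}$ with $(i,b)\ne(l,b')$ and $2\le|s|\le p$.
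\item For $\alpha\in K_\lambda$,
\[
\ev\pr_\lambda(\Lambda^ng\cdot\alpha)=\prod_{i,b}\Delta_i(g(z_{i,b}))\cdot\ev(\alpha).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The specializations $v\mapsto z_{i,b}$ give a map $U\to\bigoplus_{i,b}\C^p$. Apply $\Lambda^n$ and project to the summand $E=\bigotimes_{i,b}\Lambda^i\C^p$. Denote the result by $\alpha\mapsto\alpha[z]$. This map sends content $c$ to weight $c$. Every weight $c$ of $E$ satisfies $c^+\unlhd\lambda$, and the weight space $E_\lambda$ is spanned by $\omega=\bigotimes_{i,b}u_1\wedge\dots\wedge u_i$.

Let $B$ have content $\lambda$. The coefficient of $\omega$ in $\chi(B)[z]$ is a determinant which becomes block diagonal when the beads are arranged runner by runner. Its $j$th block is $(z^g)$, where $z$ runs over $z_{\ge j}$ and $g$ over the levels on runner $j$. Hence
\[
\alpha[z]=\ev(\alpha)\,\chi(B_0)[z]\qquad(\alpha\in K_\lambda).
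\]
Moreover, $\chi(B_0)[z]$ is $\pm\omega$ times the product of the Vandermonde determinants of the lists $z_{\ge j}$. Since $(\Lambda^ng\cdot\alpha)[z]=\bigl(\bigotimes\Lambda^ig(z_{i,b})\bigr)\alpha[z]$, we obtain (4).

The $i$ elements $y_{i,b}q^s$ all have $p$th power $z_{i,b}$. Let $\eta_{i,b}$ be the wedge of the $i$ functionals $u_j\mapsto(y_{i,b}q^s)^{p-j}$. Laplace expansion gives
\[
\tau(a_\rho)\,\tau(\alpha)=\Bigl\langle\bigotimes\eta_{i,b},\,\alpha[z]\Bigr\rangle .
\]
As $\tau(a_\rho)\ne0$, this proves (1) and (2).

The value of $\eta_{i,b}$ on $u_1\wedge\dots\wedge u_i$ is a nonzero multiple of a monomial. Up to such a factor, $C$ is therefore the product, over pairs of variables $y,y'$ of colours $i\ge l$, of
\[
\frac{(z-z')^{l}}{\prod_{s,s'}(yq^s-y'q^{s'})}.
\]
Here $z-z'=\pm\prod_k(y-q^ky')$, where $k$ runs over the residues modulo $2p$ of the same parity as $i-l$. For each such $k$ with $|k|\le i-l$, the denominator contains $(y-q^ky')^l$. Since $C$ is a Laurent polynomial, (3) follows.
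\end{proof}

\begin{cor}\label{symbol}
For $\beta\in K$, put $\sigma(\beta)=\ev\pr_\lambda(\beta\chi(B_0))$. Then
\[
\ev\pr_\lambda(\beta\alpha)=\sigma(\beta)\ev(\alpha)\qquad\text{for all }\alpha\in K_\lambda.
\]
If $\lambda=(n)$, then $\sigma(\sum_\nu k_\nu x^\nu)=\sum_\nu k_{p\nu}w^\nu$.
\end{cor}
\begin{proof}
Let $g$ be multiplication by a Laurent polynomial $h(x)=\sum h_kx^k$ with indeterminate coefficients. Then $\Lambda^ng$ is multiplication by $\prod_ah(x_a)$, and the coefficients of such products span $K$. Apply Lemma~\ref{eval}(4). For the last claim, note that $\Delta_1(g)=\sum_kh_{pk}v^k$.
\end{proof}

\begin{lemma}\label{stable}
Let $I$ be an ideal of $\Tilt(GL_n)$, and let $N_I\subset K\otimes\Q$ be the span of its characters. Then $N_I$ is stable under the Lie algebra $\mathfrak{gl}_p(\Q[v^{\pm1}])$. In particular, $K_c\subset N_I$ if and only if $K_{c^+}\subset N_I$.
\end{lemma}
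\begin{proof}
The space $N_I$ is stable under the projections $\pr_c$ and under multiplication by the power sums $\sum_ax_a^k$. For $p\nmid k$, the components of these multiplications with respect to content are the root operators $E_{jl}v^a$, $j\ne l$. For $p\mid k$ they are the scalar matrices $v^a$. These elements generate the Lie algebra. The quotient by $N_I$ is a locally finite $\mathfrak{gl}_p$-module, so its set of weights is $\Sy_p$-stable.
\end{proof}

Let $I_{\rhd\lambda}$ be the ideal generated by the tilting modules whose content $c$ satisfies $c^+\rhd\lambda$.

\begin{Prop}\label{basis}
Let $T$ be an indecomposable tilting module of content $\lambda$. Then $\ev(T)=0$ if and only if $T\in I_{\rhd\lambda}$. The nonzero elements $\ev(T)$ are distinct and form a $\Z$-basis $\B_\lambda$ of $R_\lambda$.
\end{Prop}
\begin{proof}
Put $N=\pr_\lambda N_{I_{\rhd\lambda}}$. Lemmas~\ref{pos} and~\ref{eval} give $\ev(N)=0$. It suffices to show that $\ev$ is surjective and that its kernel over $\Q$ lies in $N$.

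Take a list $v^{(j)}$ of $\lambda_j$ variables for each $j$. Identify $K_\lambda$ with the ring $A$ of Laurent polynomials symmetric in each list, by $\chi(B)\mapsto\epsilon(B)\prod_js_{\nu^{(j)}}(v^{(j)})$. Then $\ev$ is the substitution $v^{(j)}\mapsto z_{\ge j}$. Let $D_j(\xi)$ be the monic polynomial with roots $v^{(j)}$, and put $D_{p+1}=1$.

Let $J\subset A$ be the ideal generated by the coefficients of the remainders of $D_j$ modulo $D_{j+1}$. The ring $A/J$ is freely generated by the nonleading coefficients of the quotients $D_j/D_{j+1}$, with the constant terms inverted. So $\ev$ induces an isomorphism $A/J\cong R_\lambda$.

The operator $E_{jj}v^a$ acts on $A$ as multiplication by a power sum in $v^{(j)}$. Hence $N$ is an ideal of $A\otimes\Q$, by Lemma~\ref{stable}. Suppose $\lambda_{j+1}>0$. Apply $E_{j+1,j}v^a$ to the Weyl character with zero quotient and content $\lambda+\varepsilon_j-\varepsilon_{j+1}$. The result lies in $N$, and up to sign it equals
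\[
\sum_{\xi\in v^{(j+1)}}\frac{\xi^aD_j(\xi)}{D'_{j+1}(\xi)} .
\]
For $a\ge0$, this is the coefficient of $\xi^{-a-1}$ in the expansion of $D_j/D_{j+1}$ at infinity. These coefficients generate $J$, so $J\subset N$.
\end{proof}

\section{Tilting modules and centralizers of nilpotent matrices}

The aim of this section is to identify the basis $\B_\lambda$. Note that $1=\ev(T_0)$ belongs to it. Write $e_k$ for the elementary symmetric polynomials, and $\det$ for the product of a list of variables.

\begin{lemma}\label{ops}
Let $T$ be a tilting module of content $\lambda$, and let $h$ be $e_k(w_i)$ or $e_k(w_i^{-1})$. There is $T'\in\langle T\rangle$ of content $\lambda$ with $\ev(T')=h\ev(T)$. If $i<p$ and $h=e_k(w_i)$, then $T'$ can be chosen as a summand of $T\otimes V^{\otimes pk}$.
\end{lemma}
\begin{proof}
Multiplication by $x$ sends $u_j$ to $u_{j-1}$ for $j>1$, and $u_1$ to $vu_p$. Let $\pi_j$ be the projection of $U$ to runner $j$, let $s$ be an indeterminate, and put $g_j=1+sx\pi_j$. Then $\Lambda^ng_j=\exp(sF_j)$, where $F_j$ is a component of multiplication by $\ch V$ with respect to content. The element $F_j^k\ch T$ is the character of a summand of $T\otimes V^{\otimes k}$, and it is divisible by $k!$ in $K$. By (T1), $F_j^k\ch T/k!$ is also the character of such a summand.

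Suppose $i<p$. Let $g$ be the composite of all the $g_j$, applied in the order
\[
g_1;\quad g_2,\dots,g_i;\quad g_p,g_{p-1},\dots,g_{i+2};\quad g_{i+1}.
\]
The minor $\Delta_l(g)$ is the coefficient of $u_1\wedge\dots\wedge u_l$ in its own image under $\Lambda^lg$. Each $g_j$ either does nothing, or moves a bead from runner $j$ to the cyclically preceding runner if that runner is vacant. To return to the initial position, either no move or all $p$ moves must be made. For $l=p$ no move is possible. For $l<p$ the last move has to go from runner $l+1$ to runner $l$, which forces $l=i$. When $l=i$, all $p$ moves are possible. Thus
\begin{equation}\label{minors}
\Delta_i(g)=1\pm s^pv,\qquad\Delta_l(g)=1\quad(l\ne i).
\end{equation}

For $i=p$, take $g=1+sx$. Then \eqref{minors} holds again, and the coefficient of $s^k$ in $\Lambda^ng$ is multiplication by $\ch\Lambda^kV$.

In both cases, let $\ch T'$ be the coefficient of $s^{pk}$ in $\pr_\lambda(\Lambda^ng\cdot\ch T)$. Lemma~\ref{eval}(4) gives $\ev(T')=\pm e_k(w_i)\ev(T)$, with a sign independent of $T$. Taking $T=T_0$ and using Lemma~\ref{pos} shows that the sign is $+$.

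For $e_k(w_i^{-1})$, transpose $g$ and replace $v$ by $v^{-1}$. This replaces $x$ by $x^{-1}$ and $V$ by $V^*$.
\end{proof}

\begin{cor}\label{homog}
Multiplication by $\det w_i$ permutes $\B_\lambda$. Every element of $\B_\lambda$ is homogeneous in the variables of each colour.
\end{cor}
\begin{proof}
By Lemma~\ref{ops}, both $\det w_i$ and its inverse preserve the set of nonnegative integral combinations of $\B_\lambda$. This gives the first claim.

Products of elements $e_k(w_i^{\pm1})$ span $R_\lambda$, and they are nonnegative combinations of $\B_\lambda$. So any $b\in\B_\lambda$ occurs in such a product $h$. By Lemma~\ref{pos}, every monomial of $Cb$ occurs in $Ch$. Now $h$ is homogeneous in colour $i$. Comparing the largest and smallest degrees of $Cb$ and $Ch$ in that colour shows that $b$ is homogeneous too.
\end{proof}

Suppose $\lambda=\lambda'+\lambda''$, where $\lambda'$ and $\lambda''$ are partitions of $n'$ and $n''$. Then $m_i=m_i'+m_i''$, and we split the variables accordingly as $w=(w',w'')$.

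\begin{lemma}\label{glue}
Let $B'$ and $B''$ have contents $\lambda'$ and $\lambda''$, with $\min B'>\max B''$. Suppose that $b'=\ev T(B')$ and $b''=\ev T(B'')$ are nonzero. Then $\ev T(B'\cup B'')\neq 0$, and its part of lowest degree in $w''$ is $\theta b'b''$, where
\[
\theta=\prod_j(\det w'_{\ge j})^{-\lambda_j''}.
\]
\end{lemma}
\begin{proof}
Let $C'$ and $C''$ be the analogues of $C$ for $\lambda'$ and $\lambda''$. By (T2), the part of $\tau T(B'\cup B'')$ of lowest degree in $y''$ is $C'C''b'b''$ times the fixed monomial $\tau(\det_{GL_{n'}})^{-n''}$. Dividing by the lowest part of $C$ gives the assertion with some factor $\theta$ independent of $B'$ and $B''$. The same factor works for Weyl characters.

To compute it, let $B''$ have zero quotient and let $B'$ have quotient $(N,\dots,N)$ on every runner, with $N$ large. Then \eqref{evdef} gives the stated value of $\theta$ up to sign. The sign is $+$ because $C$, $C'$ and $C''$ have nonnegative coefficients.
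\end{proof}

Raising every bead of $B'$ by one level tensors $T(B')$ with $\det^p$. This multiplies $b'$ by $\prod_j\det w'_{\ge j}$. So the inequality in Lemma~\ref{glue} can always be arranged, at the cost of a product of determinants.

\begin{Theorem}\label{layer}
The basis $\B_\lambda$ consists of the characters of the indecomposable tilting $H_\lambda$-modules.
\end{Theorem}
\begin{proof}
\emph{Reduction to one colour.} Suppose that $\lambda'$ and $\lambda''$ have no colour in common. By Corollary~\ref{homog}, the element $\ev T(B'\cup B'')$ in Lemma~\ref{glue} equals its lowest part, and determinants can be removed. Hence $\B_{\lambda'}\B_{\lambda''}\subset\B_\lambda$. Both sides are bases, so they are equal. Write $\B^i_m$ for $\B_\lambda$ when $\lambda=(m,\dots,m)$ has $i$ parts. We have shown that
\begin{equation}\label{product}
\B_\lambda=\B^1_{m_1}\B^2_{m_2}\cdots\B^p_{m_p}.
\end{equation}

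\emph{Colour $p$.} Here $n=pm$, $C=1$, and $\lambda$ is the smallest content in the dominance order. So $\tau=\ev\circ\pr_\lambda$. We have $\tau(\Lambda^{pk}V)=e_k(w)$.

For a partition $\gamma$ of $d$ with at most $m$ parts, let $\mu(\gamma)$ be obtained by repeating each part $p$ times. Iterating (T2) for the subgroup $GL_p^{\,m}$ shows that $\tau T(\mu(\gamma))\ne0$. For partitions $\mu$ of $pd$, the nonzero $\tau T(\mu)$ are linearly independent symmetric polynomials of degree $d$ in $w$. By counting, they are exactly the $\tau T(\mu(\gamma))$.

Since $L(\mu(\gamma)^{\mathsf t})=L(p\gamma^{\mathsf t})=L(\gamma^{\mathsf t})^{[1]}$, applying (T3) to $\bigotimes_j\Lambda^{p\alpha_j}V$ gives
\[
\prod_je_{\alpha_j}(w)=\sum_\gamma\dim L(\gamma^{\mathsf t})_\alpha\cdot\tau T(\mu(\gamma)).
\]
By (T3) for $GL_m$, the characters $\ch T(\gamma)$ satisfy the same unitriangular system. Hence $\ch T(\gamma)\in\B^p_m$. Twisting by determinants gives all indecomposable tilting characters.

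\emph{Colour $i<p$, in degree $d\le m$.} Choose $\lambda$ with $m_i=m$ and $m_j\ge d$ for all $j<p$. Take $\gamma$ and $\mu$ as in Theorem~\ref{rock}, with $c=\lambda$. Let $B$ be a set of nonnegative beads of content $\lambda$ whose quotient has total size $d$. It is obtained from $B_0$ by $d$ moves, each raising one bead by one level. Because $m_l\ge d$ for $l<p$, a move on runner $j$ passes one bead on each of the runners $1,\dots,j-1$ and no other bead. Therefore
\[
\ev\chi(B)=\prod_js_{\nu^{(j)}}\bigl((-1)^{j-1}z_{\ge j}\bigr).
\]
Put $Z=(-1)^{i-1}z_{\ge i+1}$, and let $-Z$ be the list of its negatives. Theorem~\ref{rock} and (T3) give
\[
\ev T(\mu)=\sum_\kappa(T(\gamma):\chi(\kappa))\sum_{\alpha,\beta}c^\kappa_{\alpha,\beta^{\mathsf t}}\,s_\alpha(w_i,Z)\,s_\beta(-Z).
\]
The terms in which $\beta$ has more than $\lambda_{i+1}$ parts do not arise for $GL_n$, but they vanish. The inner sum is $s_\kappa(w_i)$, by the cancellation property of hook Schur functions. So $\ev T(\mu)=\ch T(\gamma)(w_i)$.

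By \eqref{product} and Lemma~\ref{pos}, it follows that $\ch T(\gamma)\in\B^i_m$ for every partition $\gamma$ of $d\le m$. These characters span the symmetric polynomials of degree $d$. Hence they are all the polynomial elements of $\B^i_m$ of that degree.

\emph{Colour $i<p$, in general.} Let $b'=\ev T(B_1)\in\B^i_m$. After twisting by a determinant, we may assume that $B_1$ has nonnegative beads. Then $b'$ is a polynomial, say of degree $d$. Take $m''\ge\max(d,1)$. Let $B''$ occupy the levels $0,\dots,m''-1$ on the runners $1,\dots,i$, and let $B'$ be $B_1$ raised by $m''$ levels.

The element $b=\ev T(B'\cup B'')\in\B^i_{m+m''}$ is a polynomial. By Lemma~\ref{glue}, its lowest part in $w''$ is $b'$. So $b$ has degree $d$ and $b(w',0)=b'$. By the previous step, $b=\ch T(\gamma)$ for a partition $\gamma$. By (T2), $b'$ is the character of an indecomposable tilting $GL_m$-module. Since $\B^i_m$ is a basis, all such characters occur.
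\end{proof}

For a dominant weight $\gamma$ of $H_\lambda$, let $T_\gamma$ be the indecomposable tilting $GL_n$-module of content $\lambda$ with $\ev(T_\gamma)=\ch T(\gamma)$. For any tilting $GL_n$-module $T$, let $T^\flat$ be the tilting $H_\lambda$-module with character $\ev\pr_\lambda(\ch T)$. Corollary~\ref{symbol} now reads
\begin{equation}\label{flat}
(S\otimes T_\gamma)^\flat\cong(S\otimes T_0)^\flat\otimes T(\gamma).
\end{equation}

\begin{cor}\label{order}
We have $T_\gamma\in\langle T_{\gamma'}\rangle$ if and only if $T(\gamma)\in\langle T(\gamma')\rangle$.
\end{cor}
\begin{proof}
One implication follows from \eqref{flat}. The other follows from Lemma~\ref{ops} and (T1) for $H_\lambda$.
\end{proof}

\section{Prime ideals and cells of $GL_n$}

Let $\varphi$ be a type of size $n$. Take its words with $a_1=i$ and delete their first entries. This gives a type $\varphi_i$, of some size $m_i$, and $\sum_iim_i=n$. Let $\lambda=\lambda(\varphi)$ be the corresponding partition.

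Then $f_\varphi$ is obtained from $\tau$ by specializing the $y_{i,b}$ to numbers $\prod_{j\ge2}q_j^{s_j}$. Under this specialization, $w_i$ becomes the list of entries of $d_{\varphi_i}$. The arguments of the $y_{i,b}$ have absolute value less than $\sum_{j\ge2}(p-1)\pi/p^j=\pi/p$. So Lemma~\ref{eval} gives
\begin{equation}\label{recursion}
f_\varphi(T_0)\ne0,\qquad f_\varphi(T_\gamma)=f_\varphi(T_0)\prod_if_{\varphi_i}(T(\gamma^{(i)})),
\end{equation}
where $\gamma=(\gamma^{(1)},\dots,\gamma^{(p)})$. It also shows that $f_\varphi(K_c)=0$ unless $c^+\unlhd\lambda$.

\begin{lemma}\label{trace}
For every idempotent $e\in\Bbbk\Sy_N$ we have $f_\varphi(eV^{\otimes N})=\FP(eX_\varphi^{\otimes N})$. Moreover, $f_\varphi(T)\ge0$ for all tilting modules $T$. Hence $P_\varphi$ is a prime ideal.
\end{lemma}
\begin{proof}
Let $Y$ be an object of a symmetric tensor category, and let $p\nmid k$. Define $\psi_k(Y)\in K_0\otimes\C$ as the sum of the classes of the eigenspaces of a $k$-cycle on $Y^{\otimes k}$, weighted by the Brauer lifts of the eigenvalues. This operation is additive and multiplicative in $Y$. By the orthogonality relations for Brauer characters, $[eY^{\otimes N}]$ is a polynomial in the $\psi_k(Y)$ that depends only on $e$.

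On modules for an algebraic group, $\psi_k$ raises the variables of the character to the $k$th power. By (V1) and the definition of $X_\varphi$,
\[
\FP\psi_k(X_\varphi)=\operatorname{tr}(d_\varphi^k)=f_\varphi(\psi_k(V)).
\]
This proves the first claim.

For the second, note that $f_\varphi(\det)=1$. So we may assume that $T=T(\mu)$ for a partition $\mu$. Form $\varphi^+$ by putting $1$ in front of each word of $\varphi$. Then $d_{\varphi^+}^p=d_\varphi$, and
\[
f_{\varphi^+}(St\otimes T^{[1]})=f_{\varphi^+}(St)\,f_\varphi(T).
\]
By (T3) and (T4), both $St$ and $St\otimes T^{[1]}$ are summands of tensor powers of $V$. So $f_{\varphi^+}$ is nonnegative on them. Also $f_{\varphi^+}(St)\ne0$ by \eqref{recursion}, since $T_0=St\otimes\det^{p-1}$ for $\lambda=(n)$. Thus $f_\varphi(T)\ge0$.
\end{proof}

Let $P$ be a prime ideal of $\Tilt(GL_n)$. Consider the partitions $c^+$, where $c$ is the content of an indecomposable tilting module outside $P$. A maximal one is called a \emph{maximal content} of $P$.

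\begin{Prop}\label{descent}
Let $\lambda$ be a maximal content of $P$. Let $P^\flat$ consist of the direct sums of the $T(\gamma)$ with $T_\gamma\in P$. Then $P^\flat$ is a prime ideal of $\Tilt(H_\lambda)$, and for every tilting module $T$,
\begin{equation}\label{member}
T\in P\iff(T^*\otimes T\otimes T_0)^\flat\in P^\flat .
\end{equation}
\end{Prop}
\begin{proof}
By maximality, $I_{\rhd\lambda}\subset P$. So Proposition~\ref{basis} shows that $\pr_\lambda S\in P$ if and only if $S^\flat\in P^\flat$. By Corollary~\ref{order}, $P^\flat$ is an ideal. It is proper by Lemma~\ref{stable}, and hence $T_0\notin P$.

The forward implication in \eqref{member} is now clear. For the converse, note that the coevaluation $T_0\to T^*\otimes T\otimes T_0$ lands in the component of content $\lambda$. By the triangle identity, $T\otimes T_0$ is a summand of $T\otimes\pr_\lambda(T^*\otimes T\otimes T_0)$. So the right side of \eqref{member} implies $T\otimes T_0\in P$, and then $T\in P$.

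Finally, suppose $T(\gamma)\otimes T(\gamma')\in P^\flat$. Applying \eqref{flat} twice gives, for every tilting module $S$,
\[
(S\otimes T_\gamma\otimes T_{\gamma'})^\flat\cong(S\otimes T_0\otimes T_0)^\flat\otimes T(\gamma)\otimes T(\gamma')\in P^\flat .
\]
By \eqref{member}, $T_\gamma\otimes T_{\gamma'}\in P$. Hence $T(\gamma)$ or $T(\gamma')$ lies in $P^\flat$.
\end{proof}

An indecomposable tilting $H_\lambda$-module is a tensor product of modules for the factors $GL_{m_i}$. So a prime ideal for $H_\lambda$ is the same as a tuple of prime ideals $P_i$ for these factors: $T(\gamma)$ belongs to it if and only if $T(\gamma^{(i)})\in P_i$ for some $i$.

\begin{proof}[Proof of Theorem~\ref{A}(1) and (2)]
By \eqref{recursion} and the sentence after it, $\lambda(\varphi)$ is the only maximal content of $P_\varphi$, and
\[
P_\varphi^\flat=(P_{\varphi_1},\dots,P_{\varphi_p}).
\]
So $P_\varphi$ determines $\lambda(\varphi)$ and the $P_{\varphi_i}$. Repeating this shows that it determines $\varphi$.

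Now let $P$ be any prime ideal. The zero ideal is $P_\varphi$ for the type with $d_\varphi=1$, so assume $P\ne0$. Choose a maximal content $\lambda$. It suffices to show that each component of $P^\flat$ has the form $P_{\varphi_i}$. Indeed, the $\varphi_i$ then assemble to a type $\varphi$, and $P=P_\varphi$ by \eqref{member}.

If $\lambda\ne(n)$, then all $m_i<n$, and we use induction on $n$. If $\lambda=(n)$, we use a second induction. Let $h(P)$ be the least $h$ for which some $M\in P$ has a nonzero weight space of weight $0$ and has all its weights in $[-h,h]^n$. It exists, since $T\otimes T^*$ is such a module for $0\ne T\in P$. It is positive, since $P$ is proper. We have $(M\otimes T_0)^\flat\in P^\flat$. So the last claim of Corollary~\ref{symbol} gives $P^\flat\neq0$ and $h(P^\flat)\le h(P)/p<h(P)$.

This proves (1). Part (2) follows from Lemma~\ref{ideals}(3).
\end{proof}

\begin{Prop}\label{cells}
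The map $T(\gamma)\mapsto T_\gamma$ induces a bijection
\[
\bigsqcup_\lambda\{\text{cells of }H_\lambda\}\longrightarrow\{\text{cells of }GL_n\},
\]
where $\lambda$ runs over the partitions of $n$ with at most $p$ parts.
\end{Prop}
\begin{proof}
Let $T$ be indecomposable. By Lemma~\ref{stable}, there is a partition $\lambda$ such that $T$ is a summand of $S\otimes T'$ with $T'$ of content $\lambda$. Choose $\lambda$ maximal. By adjunction, $T$ is a summand of $S\otimes\pr_\lambda(S^*\otimes T)$. So $T$ lies in the same cell as an indecomposable summand $T_1$ of $\pr_\lambda(S^*\otimes T)$. By maximality and Lemma~\ref{stable}, $T_1\notin I_{\rhd\lambda}$. Thus $T_1=T_\gamma$ for some $\gamma$, and the map is surjective.

The homomorphism $\tau$ attached to $\lambda$ is nonzero on every module in this cell, by Lemma~\ref{pos}. So $\lambda$ is the largest $c^+$ among the contents in the cell, and it is determined by the cell. Injectivity now follows from Corollary~\ref{order}.
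\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(3)]
A cell of $H_\lambda$ is a tuple of cells of its factors, and $GL_1$ has one cell. Types without repeated words satisfy the same recursion, through $\varphi\mapsto(\varphi_i)_i$. It remains to see that, for $n>1$, a cell cannot give $\lambda=(n)$ at every step. For $\lambda=(n)$ we have $T_\gamma=T_0\otimes T(\gamma)^{[1]}$ by (T4), and $p$ divides $\dim T_0$. So passing from a cell to the next one strictly decreases the least dimension of a module of content $(n)$ in it. Hence the process stops.
\end{proof}

For example, when $n=2$ the nonzero prime ideals are cut out by the matrices $\operatorname{diag}(q_j,q_j^{-1})$, $j\ge1$. This recovers the known chain of ideals for $SL_2$.

\section{Kernels of mixed Schur--Weyl duality}

Write $V_\delta$ for the generator of $\D_\delta$, so that $\End(V_\delta^{r,t})=\mathscr B_{r,t}(\delta)$. By duality, every nonzero morphism space between the objects $V_\delta^{r,t}$ is identified with a group algebra $\Bbbk\Sy_N$. If $n=\delta$ in $\Bbbk$, there is a functor $\D_\delta\to\Tilt(GL_n)$, $T\mapsto\overline T$, which sends $V_\delta$ to $V$. By the fundamental theorems of invariant theory \cite{DP}, it is full, and its kernel on morphisms is generated by the antisymmetrizer in $\Bbbk\Sy_{n+1}$.

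The next lemma is known; compare \cite[\S4]{CEO}. Put $\Sy_\infty=\bigcup_N\Sy_N$.

\begin{lemma}\label{anti}
A nonzero two-sided ideal $J$ of $\Bbbk\Sy_\infty$ contains a nonzero idempotent. It also contains the antisymmetrizer of $\Sy_N$ for all large $N$.
\end{lemma}
\begin{proof}
The algebra $\Bbbk\Sy_\infty$ has zero Jacobson radical \cite{Fo}. So $J$ is not nil, and some $J\cap\Bbbk\Sy_k$ contains an idempotent $e\ne0$.

By \cite[Theorem~24.4]{Ja}, the Specht module $S^\mu$ has a trivial submodule if each $\mu_i+1$ is divisible by a power of $p$ exceeding $\mu_{i+1}$. Choose such a partition $\mu$, of some $N$, whose diagram contains a $k\times k$ square. Every simple $\Sy_k$-module is a composition factor of the restriction of $S^\mu$. By Brauer reciprocity, the same holds for the projective cover $Q\subset\Bbbk\Sy_N$ of the trivial module.

Hence $eQ\ne0$. So $J$ contains the socle of $Q$, which is spanned by the symmetrizer. Apply this to the twist of $J$ by the sign automorphism.
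\end{proof}

\begin{lemma}\label{mixedtrace}
If $\varphi$ has size $n$ and $\delta=n$ in $\Bbbk$, then $P_{X_\varphi}=\{T\in\D_\delta\mid\overline T\in P_\varphi\}$.
\end{lemma}
\begin{proof}
The quotient of $\mathscr B_{r,t}(\delta)$ by the diagrams with a horizontal edge is $\Bbbk[\Sy_r\times\Sy_t]$, and those diagrams factor through $V_\delta^{r-1,t-1}$. By induction on $r+t$, the split Grothendieck ring of $\D_\delta$ is generated by the summands of the $V_\delta^{\otimes N}$ and their duals.

Consider two ring homomorphisms on it: $T\mapsto f_\varphi(\overline T)$, and the Frobenius--Perron dimension of the image of $T$ in $\Ver_{p^\infty}$. Both are invariant under duality, since $d_\varphi$ is conjugate to its inverse. They agree on the summands of the $V_\delta^{\otimes N}$ by Lemma~\ref{trace}, so they are equal.
\end{proof}

For an object $Y$, let $\Phi_N(Y)$ be the set of simple $\Bbbk\Sy_N$-modules $D$ with $e_DY^{\otimes N}\ne0$. Here $e_D$ is a primitive idempotent belonging to $D$. Write $\Phi(Y)=(\Phi_N(Y))_N$.

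\begin{lemma}\label{unique}
Let $X$ and $X'$ be semisimple objects of $\Ver_{p^\infty}$ of the same dimension. If $\Phi(X)=\Phi(X')$, then $X\cong X'$.
\end{lemma}
\begin{proof}
By adding copies of the word $(p,1,1,\dots)$, we can write $X=X_\varphi$ and $X'=X_{\varphi'}$ with $\varphi$ and $\varphi'$ of the same size $n\ge1$. By Lemma~\ref{trace}, $P_\varphi$ and $P_{\varphi'}$ contain the same summands of tensor powers of $V$.

The module $T_0$ for $\lambda(\varphi)$ is such a summand, because its highest weight is a $p$-core. It lies outside $P_\varphi$, hence outside $P_{\varphi'}$. So $\lambda(\varphi)\unlhd\lambda(\varphi')$, and by symmetry the two partitions are equal.

Let $i<p$, and let $\gamma$ be a partition, regarded as a weight of the factor $GL_{m_i}$. By Lemma~\ref{ops} and (T3), $T_\gamma$ is a summand of a tensor power of $V$. By \eqref{recursion}, $P_{\varphi_i}$ and $P_{\varphi'_i}$ contain the same polynomial tilting modules. Twisting by determinants shows that they are equal. Theorem~\ref{A} gives $\varphi_i=\varphi_i'$ for all $i<p$, and so $X\cong X'$ by (V2).
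\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bthm}]
In a tensor category, a tensor product of nonzero objects is nonzero. So $P_Y$ is always prime. If $\gd(Y)<\infty$, then $\dim\End(Y^{\otimes N})\le\ell(Y^{\otimes N})^2<N!$ for large $N$, and $P_Y\ne0$ by Lemma~\ref{anti}. Thus the map in the theorem is well defined. It is injective by Lemma~\ref{unique}.

Let $P$ be a nonzero prime ideal of $\D_\delta$. Let $\mathcal J$ consist of the morphisms that factor through an object of $P$. It is closed under composition and tensor product with arbitrary morphisms. By duality and Lemma~\ref{anti}, $\mathcal J$ contains the antisymmetrizer of $\Sy_{n+1}$ for all large $n$. Its trace $\delta(\delta-1)\cdots(\delta-n)$ must vanish, because $\mathbf 1\notin P$. So we can choose $n$ with $n=\delta$ in $\Bbbk$. Then $\mathcal J$ contains the kernel of the functor $T\mapsto\overline T$.

Let $I$ be the ideal of $\Tilt(GL_n)$ generated by the $\overline T$ with $T\in P$. Suppose that $S\in\D_\delta$ and $\overline S\in I$. By Lemma~\ref{ideals}(1), $\overline S$ is a summand of the image of $T\otimes T^*\otimes S$ for some $T\in P$. By fullness, $\mathrm{id}_S\in\mathcal J$, and so $S\in P$.

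Therefore $I$ is disjoint from the $\otimes$-closed class $\{\overline S\mid S\notin P\}$. By Lemma~\ref{ideals}(2) and Theorem~\ref{A}, there is a type $\varphi$ with $P=\{T\mid\overline T\in P_\varphi\}$. Lemma~\ref{mixedtrace} gives $P=P_{X_\varphi}$. The last assertion of the theorem is Lemma~\ref{ideals}(3).
\end{proof}

\section{Growth dimensions in symmetric tensor categories}

In this section, $\mathcal C$ has moderate growth. The proof of Theorem~\ref{Bthm} shows that $P_Y$ is a nonzero prime ideal for every $Y\in\mathcal C$. So $X(Y)$ exists and is unique, and $\Phi(X(Y))=\Phi(Y)$.

\begin{Prop}\label{ring}
The assignment $Y\mapsto X(Y)$ induces a ring homomorphism $K_0(\mathcal C)\to K_0(\Ver_{p^\infty})$.
\end{Prop}
\begin{proof}
The following rules hold in any symmetric tensor category; see also \cite{C3}.
\begin{enumerate}
\item[(a)] If $Y$ is an extension of $Y'$ and $Y''$, then $\Phi(Y)=\Phi(Y'\oplus Y'')$.
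\item[(b)] $\Phi_N(Y'\oplus Y'')$ consists of the composition factors of the modules induced from $D'\boxtimes D''$, where $D'\in\Phi_k(Y')$ and $D''\in\Phi_{N-k}(Y'')$.
\item[(c)] $\Phi_N(Y'\otimes Y'')$ consists of the composition factors of the modules $D'\otimes D''$, where $D'\in\Phi_N(Y')$ and $D''\in\Phi_N(Y'')$.
\end{enumerate}
For (a), note that $Y^{\otimes N}$ has an $\Sy_N$-stable filtration with graded object $(Y'\oplus Y'')^{\otimes N}$. For (b) and (c), filter the tensor powers of $Y'$ and $Y''$ by simple equivariant objects. These have the form $L\otimes D$ with $L$ and $D$ simple. Then use that tensor products of nonzero objects are nonzero.

Apply these rules in $\mathcal C$ and in $\Ver_{p^\infty}$. If $Y$ is an extension of $Y'$ and $Y''$, then $X(Y)$ and $X(Y')\oplus X(Y'')$ have the same $\Phi$ and the same dimension. The same holds for $X(Y'\otimes Y'')$ and the direct sum of the composition factors of $X(Y')\otimes X(Y'')$. Lemma~\ref{unique} finishes the proof.
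\end{proof}

Since $\ell(Y\otimes Y')\ge\ell(Y)\ell(Y')$, we have $\ell(Y^{\otimes N})\le\gd(Y)^N$ for every $N$. If $D\in\Phi_N(Y)$, then $Y^{\otimes N}$ has $\dim D$ nonzero summands isomorphic to $e_DY^{\otimes N}$. Hence
\begin{equation}\label{bound}
\dim D\le\ell(Y^{\otimes N})\le\gd(Y)^N\qquad(D\in\Phi_N(Y)).
\end{equation}

\begin{lemma}\label{lower}
If a simple object $L$ occurs at least $M\ge2$ times in $X(Y)$, then
\[
\gd(Y)\ge\frac{M-1}{11\,\FP L}.
\]
\end{lemma}
\begin{proof}
The partition $(p-1)(M-1,M-2,\dots,1)$ is a $p$-core of size $N=(p-1)M(M-1)/2$. Its Specht module $D'$ is simple, and it lies in $\Phi_N(\mathbf 1^{\oplus M})$. All its hook lengths are less than $pM$. By the hook formula,
\[
\dim D'\ge\frac{N!}{(pM)^N}\ge\Bigl(\frac{M-1}{11}\Bigr)^N .
\]

Choose $D\in\Phi_N(L)$. Then $\dim D\le\ell(L^{\otimes N})\le(\FP L)^N$. The module $D'$ is a composition factor of $D^*\otimes D\otimes D'$. So it is a composition factor of $D^*\otimes D''$ for some composition factor $D''$ of $D\otimes D'$. Thus $\dim D''\ge\dim D'/\dim D$. By rules (b) and (c), $D''\in\Phi_N(L^{\oplus M})\subset\Phi_N(Y)$. Now apply \eqref{bound}.
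\end{proof}

\begin{proof}[Proof of Theorem~\ref{Cthm}]
It remains to prove $\gd(Y)=f$ for $Y\ne0$, where $f=\FP X(Y)$. By Proposition~\ref{ring}, $Y\mapsto\FP X(Y)$ is a ring homomorphism. It is at least $1$ on simple objects. So $\ell(Y^{\otimes N})\le f^N$, and $1\le\gd(Y)\le f$.

Suppose $f>1$. Choose $r$ with $X(Y)\in\Ver_{p^r}$, and let $A$ be the sum of the Frobenius--Perron dimensions of the simple objects of $\Ver_{p^r}$. For every $k$, the object $X(Y^{\otimes k})$ lies in $\Ver_{p^r}$ and has Frobenius--Perron dimension $f^k$. So some simple object occurs in it at least $f^k/A$ times. For large $k$, Lemma~\ref{lower} gives
\[
\gd(Y)^k=\gd(Y^{\otimes k})\ge\frac{f^k/A-1}{11A}.
\]
Taking $k$th roots and letting $k\to\infty$ gives $\gd(Y)\ge f$. Finally, (V1) and (V2) show that $f\in\bigcup_r\Z[2\cos(\pi/p^r)]$.
\end{proof}

\end{document}
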